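# Local smoothing with sharp loss on nonpositively curved surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Schrödinger equation on asymptotically conic surfaces of nonpositive curvature, assuming only that the curvature does not vanish to infinite order along a trapped geodesic. The trapped set may be a thick fractal with degenerate closed geodesics embedded in it. We prove sharp local smoothing and resolvent estimates, with a loss determined by the highest order to which the curvature vanishes along a closed geodesic. On closed surfaces of the same kind, which include all non-flat real-analytic ones, the proof gives a polynomial lower bound for the mass of eigenfunctions on every open set.

## 1. Introduction

Solutions of the Schrödinger equation on $\mathbb R^n$ gain half a derivative, locally in space and on average in time [CS, Sj, Ve]. Doi [Do] showed that a single trapped geodesic destroys this estimate. The question is then how much is lost, and for unstable trapping two kinds of answer are known.

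If the trapped set is uniformly hyperbolic and satisfies a pressure condition, only $\epsilon$ derivatives are lost [Bu, Ch, NZ, Da]. In dimension two the pressure condition has been removed by means of the fractal uncertainty principle of Bourgain and Dyatlov [BD], extended to variable curvature and obstacles by Vacossin [Va] and Tao [Ta]. On closed Anosov surfaces the same principle bounds eigenfunctions from below on every open set [DJ, DJN].

If hyperbolicity degenerates, the loss can be a power. Christianson and Wunsch [CW] treated the surface of revolution with profile $(1+x^{2m})^{1/2m}$, which has one trapped geodesic, and proved that the gain is exactly $1/(m+1)$. Their work and its extensions to other warped products, such as [CM], rest on separation of variables.

The surfaces of [CW] have nonpositive curvature, and on a general nonpositively curved surface the two kinds of trapping occur together. An orbit may wander in a hyperbolic set, linger near a degenerate geodesic for an arbitrarily long time, and return, infinitely often. Because of these returns, the known estimates cannot be glued as in [DV1]. To our knowledge only the general exponential resolvent bound [CV] was available in this situation. The aim of this paper is to find the exact loss.

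Let $X$ be a smooth, connected, oriented, complete surface with Gaussian curvature $K\le0$. We assume that $X$ is closed or *asymptotically conic*. The latter means that outside a compact set the metric is $dr^2+A(r,\theta)^2d\theta^2$, with $A/r$ smooth and positive in $(1/r,\theta)$ up to $1/r=0$. A complete geodesic contained in a compact set is called *flat* if $K\equiv0$ along it. We say that $X$ has *finite type* if $K$ does not vanish to infinite order along the whole of any flat geodesic. Every non-flat real-analytic metric has finite type.

The flat geodesics are then closed and finite in number (Lemma 2.1). In Fermi coordinates along one of them,
$$K=-k(\theta)x^{2m-2}+O(x^{2m-1}),\qquad k\ge0,\quad k\not\equiv0,$$
for an integer $m\ge2$, which we call its *order*. We assume that there is at least one flat geodesic, since otherwise the trapping is uniformly hyperbolic. In the theorems, $m$ is the largest order.

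**Theorem 1 (Local smoothing).** *Let $X$ be asymptotically conic and of finite type. For $s>1/2$ and $T<\infty$,*
$$\int_0^T\|\langle r\rangle^{-s}e^{it\Delta}u_0\|^2_{H^{1/(m+1)}}\,dt\le C\|u_0\|_{L^2}^2 .$$
*The exponent $1/(m+1)$ cannot be increased.*

This follows from a resolvent estimate.

**Theorem 2.** *Under the same hypotheses, for $s>1/2$ and large $\lambda$,*
$$\|\langle r\rangle^{-s}(-\Delta-\lambda^2\pm i0)^{-1}\langle r\rangle^{-s}\|_{L^2\to L^2}\le C\lambda^{-2/(m+1)} .$$
*The reverse inequality, with another constant, holds along a sequence $\lambda\to\infty$.*

**Remark 1.1.** There is no symmetry assumption and no pressure condition. For examples, start with a convex cocompact hyperbolic surface and straighten its funnels into cones. Then, in the collar of a simple closed geodesic, replace the profile $\cosh x$ by a strictly convex function equal to $c+x^{2m}$ near $0$.

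Both theorems come from an estimate on closed surfaces. We write $\|\cdot\|_\omega$ for the norm of $L^2(\omega)$.

**Theorem 3.** *Let $X$ be closed and of finite type, and let $\omega\subset X$ be open and nonempty. For small $h$ and all $u\in H^2(X)$,*
$$\|u\|\le Ch^{-\frac{m-1}{2(m+1)}}\|u\|_\omega+Ch^{-\frac{2m}{m+1}}\|(-h^2\Delta-1)u\| .$$
*If $-\Delta u=\lambda^2u$ with $\lambda\ge2$, then*
$$\|u\|_\omega^2\ge c\,\lambda^{-\frac{m-1}{m+1}}(\log\lambda)\,\|u\|^2 ,$$
*and $\|u\|_{\omega'}\le C\|u\|_\omega$ for every open $\omega'$ whose closure misses the flat geodesics. The constants do not depend on $u$, $h$ or $\lambda$.*

**Remark 1.2.** Theorem 3 extends the control of eigenfunctions in [DJN] beyond Anosov flows. It applies even if almost all the mass concentrates on a flat geodesic, a case in which the entropy bounds of Rivière [Ri] give no information. We do not claim that eigenfunctions attain the lower bound. Flat strips and infinite-order degeneracy are not treated here.

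Here is an outline of the proof. After blowing up the flat orbits and changing time, the flow becomes uniformly hyperbolic on a noncompact space. A wave which avoids $\omega$ should have gaps along unstable curves, coming from its future, and along stable curves, coming from its past. An uncertainty principle forbids having both. This is the mechanism of [BD, DJ, DJN].

The difficulty is that the gaps disappear at many scales. An orbit leaving a flat geodesic produces no unstable gaps, and an orbit approaching one produces no stable gaps. We show, however, that expansion is faster than contraction during an approach, and slower during a departure. Consequently the proportions of scales with unstable gaps and with stable gaps add up to more than one, so the two must occur together. A commutator turns this count into a statement about the wave, and Beurling's gap theorem gives the contradiction.

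Several tools are borrowed. The commutant is an escape function regularized at the uncertainty scale, as in Sjöstrand–Zworski [SZ], and it uses a local Ehrenfest time, as in [DJN]. The Riccati estimates are a scaled form of those of Gerber–Wilkinson [GW]; see also [LMM]. Near a flat geodesic we adapt the two-parameter argument of [CW]. That unique continuation needs gaps only at a sparse set of scales is also observed by Badalucco and Franchi [BF].

## 2. The geodesic flow

In Sections 2 and 3 the surface is closed. Let $\varphi_t$ be the geodesic flow on $M=S^*X$ and $\mathsf H$ its generator. Let $\Gamma\subset M$ be the union of the flat orbits, and put $M_0=M\setminus\Gamma$.

### 2.1. Flat geodesics

**Lemma 2.1.** *$\Gamma$ is a finite union of periodic orbits.*

*Proof.* Since $\Gamma$ is compact and invariant, it suffices to show that each of its points is isolated in a transversal. Otherwise distinct flat geodesics in the universal cover converge to a flat geodesic $\gamma$. Over a compact piece of $\gamma$ they are graphs $x=x_i(\theta)$ in Fermi coordinates, each with at most one zero. For all but countably many $\theta$, the zeros $x_i(\theta)\neq0$ of $K(\cdot,\theta)$ accumulate at $0$. Hence $K$ vanishes to infinite order along $\gamma$, which is excluded. ∎

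When we work near one orbit of $\Gamma$, the letter $m$ denotes its own order. In Fermi coordinates on an immersed annulus the metric is $dx^2+A^2d\theta^2$, where
$$A=1+O(x^{2m}),\qquad A_x/A=q(\theta)x^{2m-1}+O(x^{2m}).$$
Here $q\ge0$, and we write its mean as $m\kappa>0$. If $\xi$ is the $dx$ component of a unit covector, the flow is
$$\dot x=\xi,\qquad\dot\xi=(1-\xi^2)A_x/A,\qquad\dot\theta=\sqrt{1-\xi^2}/A .$$
Set
$$Y=\kappa x^{2m},\qquad \ell=(m\xi^2+Y)^{1/2m},\qquad v=\ell^{m-1},\qquad Z=(\xi^2-Y)/\ell^{2m}.$$
Averaging in $\theta$ gives the model field $\mathsf H_0=\xi\partial_x+m\kappa x^{2m-1}\partial_\xi$, which conserves $\xi^2-Y$. Its separatrices are $\{Z=0\}$. They are incoming where $x\xi<0$ and outgoing where $x\xi>0$.

For small $d\ge0$ put $\ell_*=(d^{2m}+\ell^{2m})^{1/2m}$. Direct computation gives
$$\mathsf H_0\frac{x\xi}{\ell_*^{m+1}}=\frac{d^{2m}(\xi^2+mY)+m(\xi^2-Y)^2}{\ell_*^{3m+1}},\qquad x\xi\,\mathsf H_0\ell_*=\frac{(m+1)Y\xi^2}{\ell_*^{2m-1}} .\tag{2.1}$$
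Let $Q$ be a periodic primitive of $q-m\kappa$. If $a(x,\xi)$ satisfies $|\partial_x^i\partial_\xi^ja|\le C_{ij}\ell_*^{-i-mj}$, then
$$a^\sharp=a-Q(\theta)x^{2m-1}\partial_\xi a\qquad\text{satisfies}\qquad\mathsf Ha^\sharp=\mathsf H_0a+O(\ell_*^m),\tag{2.2}$$
with the corresponding bounds on derivatives.

Extend $\ell$ and $v$ to smooth functions $M_0\to(0,1]$ invariant under time reversal. We call $n=\log(1/\ell)$ the *depth* and $\tau=\int v\,dt$ the *slow time*. We have
$$|\mathsf H\log\ell|+|\mathsf H\log v|\le Cv,\qquad|K|\le Cv^2 .$$
In particular the slow time is unbounded in both directions on each orbit in $M_0$.

A tangent vector to $M$ has a flow component $J_0$, which is conserved, and normal Jacobi data $(J,J')$. Near $\Gamma$, with $\xi=\sin\vartheta$,
$$J_0=\sin\vartheta\,dx+A\cos\vartheta\,d\theta,\quad J=\cos\vartheta\,dx-A\sin\vartheta\,d\theta,\quad J'=d\vartheta-A_x\,d\theta.\tag{2.3}$$
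We give $M_0$ the metric
$$G=J_0^2+(J/\ell)^2+(J'/\ell v)^2 ,$$
which near $\Gamma$ is comparable to $d\theta^2+\ell^{-2}dx^2+\ell^{-2m}d\xi^2$. The functions $\log\ell$, $\log v$, $K/v^2$ and $v^{-1}\mathsf H\log\ell$ have $G$-bounded differentials. The Jacobi equation gives
$$\|d\varphi_t\|_G\le Ce^{C|\tau|}.\tag{2.4}$$
From now on, *Hölder* means bounded and uniformly Hölder continuous for $G$.

We shall use the following **rescaling principle**. Suppose $d_i=\ell(\rho_i)\to0$, and regard $(x/d_i,\xi/d_i^m)$ along the orbit of $\rho_i$ as a function of $d_i^{m-1}t$. A subsequence converges, on bounded intervals of slow time, to an orbit of $\mathsf H_0$. Moreover $-K/d_i^{2m-2}$ converges weakly to $m(2m-1)\kappa x^{2m-2}$, and Jacobi fields converge to solutions of the linearized model equation. This follows from the Arzelà–Ascoli theorem, because $q(\theta)$ converges weakly to its mean in the rescaled time.

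### 2.2. Hyperbolicity in the metric $G$

Let $U_+\ge0$ and $-U_-\le0$ be the unstable and stable solutions of the Riccati equation $\mathsf HU+U^2+K=0$. They define invariant line bundles $E_\pm=\{J_0=0,\ J'=\pm U_\pm J\}$.

**Lemma 2.2.** *We have $U_\pm\asymp v$, and $U_\pm/v$ is Hölder.*

*Proof.* We first show that, for some $T_0$ and $c>0$,
$$\int_{0\le\tau\le T_0}|K(\varphi_t\rho)|\,dt\ge c\,v(\rho),\qquad\rho\in M_0.\tag{2.5}$$
For small $\ell(\rho)$ this follows by rescaling, since $x$ cannot vanish on an interval along a nonzero model orbit. It follows that $K$ cannot vanish identically on a forward half-orbit in $M_0$, for such an orbit would accumulate only on $\Gamma$. Compactness now gives (2.5) for the remaining $\rho$.

By time reversal it is enough to treat $U_+$. The inequality $\mathsf HU_+\le Cv^2-U_+^2$, used on the preceding unit of slow time, gives $U_+\le Cv$. Let $J>0$ solve $J'=U_+J$. Then $J''=|K|J$, so (2.5) on the preceding $T_0$ units gives $J'\ge cvJ$. Thus $U_+\asymp v$, and $J$ grows exponentially in slow time.

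Take $\rho,\tilde\rho$ at small distance $\epsilon$. By (2.4) their orbits stay within $\epsilon^{1/2}$ of each other for $-\tau_1\le\tau\le0$, where $\tau_1=c|\log\epsilon|$. Normalize their unstable Jacobi fields by $J(0)=\tilde J(0)=1$, and integrate
$$(J'\tilde J-J\tilde J')'=(\tilde K-K)J\tilde J$$
over this interval. Since $vJ\asymp J'$ and $J'$ is nondecreasing, the initial term is $O(v(\rho)e^{-c\tau_1})$. The integral is at most $C\epsilon^{1/2}\int J'\tilde J'\,dt\le C\epsilon^{1/2}v(\rho)$. This proves Hölder continuity. ∎

**Lemma 2.3.** *There are functions $\Lambda_\pm\asymp v$ and $\sigma$ on $M_0$, with $\Lambda_\pm/v$ and $\sigma+\log(\ell^2v)$ Hölder, such that:*

1. *$|d\varphi_te|_G\asymp\exp\big(\pm\int_0^t\Lambda_\pm\big)|e|_G$ for $e\in E_\pm$ and all $t$;*
2. *$\Lambda_+-\Lambda_-=\mathsf H\sigma$;*
3. *$\Lambda_\pm-\Lambda_\mp\ge cv$ wherever $\ell$ and $|Z|$ are sufficiently small and $\mp x\xi>0$.*

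*Proof.* Put $f_\pm=U_\pm\mp\mathsf H\log\ell$ and $\sigma_0=-\log\big(\ell^2(U_++U_-)\big)$. These satisfy (1) by the definition of $G$ and (2) by the Riccati equation. We shall average them to obtain positivity.

We claim that, for some $T_1$, the integral $\int_0^tf_+$ reaches $1$ within slow time $T_1$ on every orbit. If not, there are $\rho_i$ along whose orbits $J/\ell$ grows by at most the factor $e$ during slow time $i$. As $J$ grows exponentially and $\ell\le1$, we get $\ell(\rho_i)\to0$. Rescaling produces a model orbit with $\ell\to\infty$, and a solution of its linearized equation with $J,J'>0$ and $J\le C\ell$.

On that orbit we may assume that eventually $x,\xi>0$ and $\xi\asymp\ell^m$. The function $\xi$ also solves the linearized equation. For small $c>0$ the solution $J-c\xi$ has positive Cauchy data, so it remains positive. Thus $J\ge c'\ell^m$, a contradiction since $m\ge2$.

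Concatenating, and using time reversal for $f_-$, we find that $\int_{0\le\tau\le T}f_\pm\,dt\ge1$ on all orbits when $T$ is large. Define
$$\Lambda_\pm=\frac vT\int_{0\le\tau\le T}f_\pm\circ\varphi_t\,dt,\qquad\beta_\pm=\int_{0\le\tau\le T}(1-\tau/T)\,f_\pm\circ\varphi_t\,dt .$$
Then $\Lambda_\pm=f_\pm+\mathsf H\beta_\pm$, and $\Lambda_\pm/v$ and $\beta_\pm$ are Hölder by (2.4). So (1) and (2) hold with $\sigma=\sigma_0+\beta_+-\beta_-$.

Finally, $T(\Lambda_+-\Lambda_-)/v$ is the increment of $\sigma_0=(m+1)n+O(1)$ over slow time $T$. On an incoming model separatrix $n$ increases linearly in slow time, and on an outgoing one it decreases linearly. Fixing $T$ large and rescaling gives (3). ∎

### 2.3. Unstable curves

Let $\Phi^\pm_r$ be the flow of $\pm\mathsf H/\Lambda_\pm$, and let $\alpha$ be a common Hölder exponent for the functions above. We state the next two lemmas for $E_+$. Their time reversals hold for $E_-$.

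**Lemma 2.4.** *There is $\epsilon_0>0$ with the following property. Let $\varphi_t\rho=\Phi_r^+\rho$ with $r\ge0$. Let a curve starting at $\rho$ have length $l$, and let $l_+$ be the integral of the norm of the $E_+$ component of its velocity. Suppose that*
$$D:=e^rl_++(1+r)^{1/\alpha}l\le\epsilon_0 .$$
*Then its image under $\varphi_t$ has length at most $CD$. Moreover, for $\rho'$ on the curve and $f/v$ Hölder of exponent $\alpha$,*
$$\int_0^t|f(\varphi_{t'}\rho)-f(\varphi_{t'}\rho')|\,dt'\le C_fD^\alpha .$$

*Proof.* As long as the integrals of $\Lambda_+$ along the orbits from the curve differ by at most $1$, the image at time $t'$ has length at most $C(e^{r'}l_++l)$, where $r'=\int_0^{t'}\Lambda_+$. Since $dr'\asymp v\,dt'$, the integral in the statement is then at most
$$C\int_0^r(e^{r'}l_++l)^\alpha dr'\le CD^\alpha .$$
Taking $f=\Lambda_+$ closes the continuity argument. ∎

Integral curves of $E_+$ exist by Peano's theorem. By Lemmas 2.3 and 2.4 we can fix $\epsilon_1>0$ so that the following holds.

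> **(E)** For every $\rho$ and every large $r$, there is a curve from $\rho$, tangent to $E_+$ and of length at most $Ce^{-r}$, to which Lemma 2.4 applies and whose image has length $\epsilon_1$.

We also take $\epsilon_1$ so small that the depth varies by at most $1$ on a curve of that length.

**Lemma 2.5.** *Consider a $C^1$ curve of length $\epsilon_1$, tangent to $E_+$ and starting at $\rho$.*

1. *If $n(\rho)\le n_0+1$, then every point of $X$ is reached by a geodesic from the curve within a time depending only on $n_0$.*
2. *If $\delta$ is small, and $\ell\le\delta$, $|Z|\le2\delta$ and $x\xi<0$ at $\rho$, then the curve contains a point with $|Z|\ge\delta$.*

*Proof.* (1) The geodesics from the curve define a local diffeomorphism into $X$, with induced metric $dt^2+J(s,t)^2ds^2$. Each $J(s,\cdot)$ is convex, with $J'(s,0)\ge c(n_0)J(s,0)$. Hence after a bounded time the wavefront is longer than $3\operatorname{diam}X$. Parametrize it by arclength at that time. On the following square of side $3\operatorname{diam}X$, the induced metric dominates the Euclidean one. So every minimizing geodesic from the image of the center lifts to the square.

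(2) By (2.3), the vector of $E_+$ with $J=\ell$ has $dx\asymp\ell$ and $d\xi\asymp\ell^m$, both positive. When $x\xi<0$, the two terms of
$$d(\xi^2-Y)=2\xi\,d\xi-2m\kappa x^{2m-1}dx$$
have the same sign. Therefore $|dZ|\ge c-C|Z|$ on this vector. A curve remaining in $\{|Z|\le2\delta\}$ thus has length $O(\delta)<\epsilon_1$. ∎

We fix $\delta$ so small that Lemma 2.3(3) also applies for $\ell\le\delta$ and $|Z|\le2\delta$.

## 3. Positive commutators

### 3.1. A weighted estimate

Write points of $T^*X$ as $(z,\zeta)$, and let $p=|\zeta|^2$ and $P=-h^2\Delta-1$. Functions on $M_0$ are extended homogeneously of degree zero, so that $H_p=2\sqrt p\,\mathsf H$ on them. Fix a compact set $\omega_1\subset\omega$, suppose that
$$Pu=f_1+f_2,\qquad\operatorname{supp}f_2\subset\omega_1,$$
and set
$$\mathcal R=h^{-1}\|f_1\|\|u\|+h^{-1}\|f_2\|\big(\|u\|_\omega+h\|u\|\big)+\|Pu\|^2 .$$
Let $\tilde u=\chi_0(P)u$, where $\chi_0\in C_c^\infty((-\frac18,\frac18))$ equals $1$ near $0$. Then $\|u-\tilde u\|\le C\|Pu\|$.

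We use finitely many charts $\iota$: a Fermi chart for each orbit of $\Gamma$, and ordinary coordinate charts. In each chart, $\operatorname{Op}$ is Weyl quantization on half-densities. In a Fermi chart all symbols are periodic in $\theta$, and operator inequalities pass from $\mathbb R^2$ to the cylinder by truncating to many periods.

Let $\chi\in C_c^\infty((\frac12,\frac32))$ equal $1$ on $[\frac34,\frac54]$. Choose a smooth partition $\sum_c\psi_c^2=\chi(p)$ away from the cone over $\Gamma$, in which each $\psi_c$ is $\sqrt{\chi(p)}$ times a function on $M_0$. We call the indices *cells*. There are two kinds:

- Finitely many cells lie in ordinary charts, away from $\Gamma$. For them set $v_c=1$ and $h_c=h$.
- The others are dyadic shells $\ell\asymp d_c=2^{-j}$ in the Fermi charts. For them set $v_c=d_c^{m-1}$ and $h_c=h/d_c^{m+1}$.

Let $\tilde\psi_c$ be a similar cutoff, equal to $1$ near $\operatorname{supp}\psi_c$. Let $u_\iota$ be $\tilde u$ written in the chart $\iota$, after a fixed microlocal cutoff. This cutoff is the identity near the cells of that chart (and near its flat orbit), and it vanishes near all other flat orbits. For a cell $c$ in the chart $\iota$, put $u_c=\operatorname{Op}(\psi_c)u_\iota$. Define
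$$\mathcal N^2=\sum_{c:\,h_c\le1}v_c\big(\|u_c\|^2+h_c\|u_\iota\|^2\big).$$
In a Fermi chart $\sum v_ch_c\asymp h^{(m-1)/(m+1)}$. Thus $\mathcal N^2$ is the mass of $u$ weighted by $v$, with the weight frozen below the uncertainty scale $\ell^{m+1}=h$. It controls $\tilde u$ microlocally away from $\Gamma$, and
$$\|\tilde u\|^2\le C\mathcal N^2+C\sum_{\iota\ \mathrm{Fermi}}\|u_\iota\|^2\le Ch^{-1}\mathcal N^2.\tag{3.1}$$
Errors of size $O(h^\infty)\|u\|^2$ are therefore harmless, and we omit them.

**Proposition 3.1.** *In the Fermi chart of an orbit of order $m$, for small $h$,*
$$h^{\frac{m-1}{m+1}}\|u_\iota\|^2\le C|\log h|^{-1}\mathcal N^2+C\mathcal R .$$

**Proposition 3.2.** *For small $h$, we have $\mathcal N^2\le C\|u\|_\omega^2+C|\log h|\,\mathcal R$.*

*Proof of Theorem 3.* Let $v_h=h^{(m-1)/(m+1)}$, with $m$ the largest order. The two propositions and (3.1) give
$$v_h\|u\|^2\le C|\log h|^{-1}\|u\|^2_\omega+C\mathcal R.\tag{3.2}$$
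Absorbing the factors $\|u\|$ in $\mathcal R$, we obtain
$$\|u\|\le Cv_h^{-1/2}\big(\|u\|_\omega+h^{-1}\|f_2\|\big)+Cv_h^{-1}h^{-1}\|f_1\|.\tag{3.3}$$
With $f_2=0$ this is the first assertion. For eigenfunctions take $h=1/\lambda$, so that $\mathcal R=0$. Then (3.2) is the second assertion, and Proposition 3.2 gives the third. Bounded $\lambda$ is covered by unique continuation. ∎

### 3.2. The calculus in a cell

In the cell $c$ we use the coordinates
$$w=\big((v_c/h)^{1/2}z,\ (hv_c)^{-1/2}\zeta\big),$$
in which $\operatorname{Op}$ becomes Weyl quantization with Planck constant $1$. Let $S(1)$ be the class of symbols whose $w$-derivatives are all bounded. Each $w$-derivative of $\psi_c$ or $\tilde\psi_c$ gains a factor $h_c^{1/2}$.

In a Fermi chart $p=\xi^2+\eta^2+O(x^{2m})\eta^2$, where $\eta$ is dual to $\theta$, and $d_c^{2m}h_c=hv_c$. Hence in every cell
$$|\partial_w^\gamma p|\le C_\gamma\,hv_c\,h_c^{(|\gamma|-2)/2},\qquad|\gamma|\ge2,\tag{3.4}$$
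with at most polynomial growth away from the cell. The Weyl symbol of $P$ is $p-1+O(h^2)$. We record three consequences of the standard calculus.

**(a) Summation.** Let $a_c$ be bounded in $S(1)$, and $O(h_c)$ with all derivatives outside $\operatorname{supp}\tilde\psi_c$. Then
$$\sum_{h_c\le1}v_c\,|\langle\operatorname{Op}(a_c)u_\iota,u_\iota\rangle|\le C\mathcal N^2 .$$
Indeed, modulo $O(h_c)$ we may insert a slightly larger cutoff on both sides. The elliptic estimate then bounds the $c$-th pairing by $C\sum\|u_{c'}\|^2+Ch_c\|u_\iota\|^2$, where $c'$ runs over boundedly many neighboring cells.

**(b) Source terms.** Each commutant $B$ below is self-adjoint, is microsupported where the cutoff defining $u_\iota$ is the identity, and has kernel $O(h^\infty)$ at a fixed distance from the diagonal. Its pairing with $f_2$ therefore involves only $u|_\omega$, up to $O(h^\infty)$. So
$$h^{-1}|\langle[P,B]u_\iota,u_\iota\rangle|\le C(1+\|B\|)\mathcal R .$$

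**(c) Change of chart.** Charts overlap only where $v_c\asymp1$. There a change of coordinates alters the quantization of a symbol in $S(1)$ by an operator of norm $O(h^{1/2})$, microlocalized away from $\Gamma$. To see this, expand the coordinate change about the midpoint of $z$ and $z'$. The arguments of the symbol and the half-density factor change by $O(|z-z'|^2)$. So the error in the amplitude is $h^{1/2}$ times a quadratic form in $(z-z')/h^{1/2}$ with coefficients of class $S(1)$. Integrate by parts twice in $\zeta$ and apply the Calderón–Vaillancourt theorem.

### 3.3. Proof of Proposition 3.1

As in [CW], introduce a second parameter $\tilde h$, to be fixed small. Take $d=(h/\tilde h)^{1/(m+1)}$ in the definition of $\ell_*$, and set
$$a_0=x\xi\,\ell_*^{-m-1}(2-d/\ell_*).$$
By (2.1), and since $m\ge2$,
$$\mathsf H_0a_0\ge\frac d{\ell_*}\cdot\frac{d^{2m}(\xi^2+mY)+m(\xi^2-Y)^2+(m+1)Y\xi^2}{\ell_*^{3m+1}}\ge c\,d^{m-1}\frac{\ell^{2m}}{\ell_*^{2m}} .\tag{3.5}$$
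Let $F$ be $\chi(p)$ times a fixed function of $\log\ell_*/\log h$ with values in $[0,1]$, equal to $1$ for $\ell_*\le h^{1/(2m+2)}$ and to $0$ for $\ell_*\ge h^{1/(4m+4)}$. Our commutant is $a=(Fa_0)^\sharp/(2\sqrt p)$.

We use the Weyl–Hörmander calculus [Hö, §§18.5–18.6] for the slowly varying, temperate metric
$$\mathbf g=\ell_*^{-2}dx^2+\ell_*^{-2m}d\xi^2+d\theta^2+d\eta^2 .$$
Here $\ell_*$ is formed with the unnormalized $\xi$ and capped at $1$. The Planck function is $h/\ell_*^{m+1}\le\tilde h$. We have $a\in S(1,\mathbf g)$, and by (2.2),
$$H_pa-F\mathsf H_0a_0\in S\big(|\log h|^{-1}\ell_*^{m-1},\mathbf g\big).$$

The commutator with $\xi^2+\eta^2$ is computed exactly by the Poisson bracket. The rest of $p$ has size $\ell_*^{2m}$, so the remainder in the symbol of $ih^{-1}[P,\operatorname{Op}(a)]$ has size
$$\ell_*^{m-1}(h/\ell_*^{m+1})^2+h\le C\tilde h^2d^{m-1}$$
for small $h$. Also, $(1-F)d^{m-1}=O(h^{c}\ell_*^{m-1})$ on the microsupport of $u_\iota$.

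Put $b=F\mathsf H_0a_0+(1-F)d^{m-1}$. We apply (b) to the commutator. We apply (a) to the errors, except in the core $\ell\lesssim h^{1/(m+1)}$, where $L^2$ boundedness suffices. The result is
$$\langle\operatorname{Op}(b)u_\iota,u_\iota\rangle\le C\tilde h^2d^{m-1}\|u_\iota\|^2+C_{\tilde h}\big(|\log h|^{-1}\mathcal N^2+\mathcal R\big).\tag{3.6}$$

By (3.5), $b\ge cd^{m-1}b_1$ and $b_1\ge b_2/2$, where
$$b_1=\frac{\xi^2+x^{2m}}{d^{2m}+\xi^2+x^{2m}},\qquad b_2=\frac{\xi^2}{d^{2m}+\xi^2}+\frac{x^{2m}}{d^{2m}+x^{2m}} .$$
Apply the Fefferman–Phong inequality [Hö, Theorem 18.6.8] to the first comparison with the metric $\mathbf g$, and to the second with $\ell_*$ replaced by $d$. This gives
$$\operatorname{Op}(b)\ge d^{m-1}\big(c\operatorname{Op}(b_2)-C\tilde h^2\big).$$
For small $\epsilon$, the product of the spectral projections onto $|x|\le\epsilon h^{1/(m+1)}$ and $|\xi|\le\epsilon h^{m/(m+1)}$ has norm at most $1/2$. The complementary projections therefore add up to at least $1/2$, which gives $\operatorname{Op}(b_2)\ge c\tilde h^{2m/(m+1)}$. Since $2m/(m+1)<2$, we can fix $\tilde h$ so that this dominates both $\tilde h^2$ errors. The proposition follows from (3.6). ∎

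### 3.4. Symbols depending on one variable

We prove Proposition 3.2 by contradiction. For the rest of Section 3, fix a sequence $h\to0$ along which
$$\mathcal N=1,\qquad\|u\|_\omega\to0,\qquad|\log h|\,\mathcal R\to0 .$$
Pass to a subsequence on which $v_c\|u_c\|^2$ converges for each fixed cell. All further limits of numbers are taken along a fixed nonprincipal ultrafilter.

Call a cell *active* if $h_c\le|\log h|^{-1/2}$. By Proposition 3.1, for each fixed $c_0>0$,
$$\sum_{c_0|\log h|^{-1/2}\le h_c\le1}v_c\|u_\iota\|^2=O(|\log h|^{-1/2}),\qquad\sum_{c\ \mathrm{active}}v_c\|u_c\|^2\to1.\tag{3.7}$$
From now on, sums are over active cells. Put
$$L=\tfrac12\big(|\log h|-\sigma\big).$$
In the cell $c$ we have $e^{-L}\asymp h_c^{1/2}$, so $L\to\infty$ uniformly.

On tangent vectors, define the linear forms
$$y_\pm=(hv)^{-1/2}(U_\mp J\pm J').$$
The form $y_\pm$ annihilates $E_\mp$, the flow direction and the radial direction. By (2.3) and Lemma 2.2, the following hold in the coordinates $w$.

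- A vector $e$ has $G$-norm at most $Ce^{-L}|e|$, and the two quantities are comparable if $e\in E_\pm$.
- The $E_\pm$ component of $e$ has $G$-norm $\asymp e^{-L}|y_\pm(e)|$.
- The forms $y_\pm$ are bounded, and they vary by $o(1)$ on balls of fixed radius.
- Their Poisson bracket has absolute value $\asymp(U_++U_-)/v\asymp1$, because $J$ and $|\zeta|J'$ are canonically conjugate.

Consider families $a=(a_{h,c})$ of continuous real functions defined near $\operatorname{supp}\tilde\psi_c$. Such a family is *$\pm$-regular* if for every $\epsilon'>0$ there is $\epsilon>0$ such that, for each $R$ and all small $h$,
$$|w-w'|\le R,\quad|y_\pm(w-w')|\le\epsilon\quad\Longrightarrow\quad|a(w)-a(w')|\le\epsilon' .$$
Let $\mathcal L_\pm$ be the algebra of bounded $\pm$-regular families, with the seminorm $\limsup_h\sup|a|$. Translates $a(w_h+\cdot)$ of such a family converge locally uniformly, along subsequences, to functions of the limiting form $y_\pm$ alone. Hölder functions on $M_0$ belong to both algebras.

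Call $a$ *smooth* if it is bounded in $S(1)$. Smooth families are dense, by mollification. When quantizing in the cell $c$ we always insert the factor $\tilde\psi_c$. For smooth $a\in\mathcal L_\pm$, set
$$\mu(a)=\lim\sum_c\langle\operatorname{Op}(va)u_c,u_c\rangle .$$

**Lemma 3.3.** *The functional $\mu$ extends to a bounded positive functional on each $\mathcal L_\pm$, with $\mu(1)>0$. If $a\in\mathcal L_\pm$ is smooth and $\mu(a^2)=0$, then $\lim\sum_cv_c\|\operatorname{Op}(a)u_c\|^2=0$.*

*Proof.* The Weyl product of two functions of the same linear form is their pointwise product. The Weyl product is also continuous under locally uniform convergence of bounded sequences in $S(1)$. Translating to arbitrary base points, we conclude that $a\#a'-aa'\to0$ in $S(1)$ for smooth $a,a'\in\mathcal L_\pm$, uniformly in $c$. Hence $\operatorname{Op}(a)\operatorname{Op}(a')-\operatorname{Op}(aa')\to0$ in norm.

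For $a\ge0$, apply this to the square root of $(a+\epsilon)v/v_c$ to get positivity. Positivity implies boundedness, and so $\mu$ extends by density. By (3.7), $\mu(v_c/v)=1$, so $\mu(1)>0$. Finally, the limit in the last assertion equals $\mu(a^2v_c/v)\le C\mu(a^2)$. ∎

**Lemma 3.4.** *Let $b=b_h$ be a function on $M_0$ which is continuously differentiable along the flow. Suppose that, on the active cells, $b$ is $\pm$-regular, $|b|\le CL$, and $v^{-1}\mathsf Hb\in\mathcal L_\pm$. Then $\mu(v^{-1}\mathsf Hb)=0$.*

*Proof.* Replace $b$ by $b/(2\sqrt p)$, so that $H_pb$ is the original $\mathsf Hb$. This preserves regularity, because $Lh_c^{1/2}\to0$.

In each cell let $b_c=b*\varrho_\epsilon$, where $\varrho_\epsilon$ is a mollifier of radius $\epsilon$ in $w$. In these coordinates the field $V=H_p$ is divergence free. By (3.4), $v_c^{-1}\nabla V$ is bounded and its derivatives are $o(1)$. We have
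$$H_pb_c-(H_pb)*\varrho_\epsilon=\int\big(V(w)-V(w')\big)\cdot\nabla\varrho_\epsilon(w-w')\,\big(b(w')-b(w)\big)\,dw' .$$
The right side is at most $Cv$ times the oscillation of $b$ on an $\epsilon$-ball. Thus $(v^{-1}H_pb_c)$ is a smooth element of $\mathcal L_\pm$, and it tends to $v^{-1}H_pb$ as $\epsilon\to0$.

Fix $\epsilon$, and in each chart use the commutant $B=\sum_c\operatorname{Op}(\psi_c^2b_c)$. The dyadic pieces are almost orthogonal, so $\|B\|\le C|\log h|$. By (b), the commutator pairing tends to $0$. The Weyl commutator has no second-order term, so (3.4) gives
$$ih^{-1}[P,\operatorname{Op}(\psi_c^2b_c)]=\operatorname{Op}\big(H_p(\psi_c^2b_c)\big)+v_ch_c^{1/2}|\log h_c|\operatorname{Op}(a_c),$$
with $a_c$ as in (a). The remainders contribute $o(1)$.

We move the main terms onto the functions $u_{c'}$, using $\sum\psi_{c'}^2=\chi(p)$, property (c), and the relation $\psi_{c'}\#a\#\psi_{c'}=\psi_{c'}^2a+O(h_{c'}^{1/2})$ for $a\in S(1)$. The errors have the same size as before. We obtain
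$$\mu(v^{-1}H_pb_c)=-\lim\sum_{c'}\langle\operatorname{Op}(e)u_{c'},u_{c'}\rangle,\qquad e=\sum_cb_c\,H_p\psi_c^2 ,$$
where $c'$ runs over the active cells and their neighbors.

Near the deepest active cells $L=O(\log|\log h|)$, so these cells contribute $o(1)$ by (3.7). In all the others $\sum_cH_p\psi_c^2=0$, and hence $e=\sum_c(b_c-b)H_p\psi_c^2$. There $e/v$ is a smooth element of $\mathcal L_\pm$ which tends to $0$ as $\epsilon\to0$. The boundedness of $\mu$ finishes the proof. ∎

Let $\Lambda=(\Lambda_++\Lambda_-)/2$ and
$$\bar\mu(a)=\mu(a\Lambda/v)/\mu(\Lambda/v).$$
Call $\phi=\phi_h:M_0\to[0,1]$ *admissible* if $|d\phi|_G\le C$ and $|\mathsf H\phi|\le Cv$. For fixed $s\in\mathbb R$, define
$$\phi^{s,\pm}(\rho)=\phi\big(\Phi^\pm_{L(\rho)-s}\,\rho\big).$$
This reads $\phi$ at the future or past time when a length $e^s$ in the coordinates $w$ has been stretched to unit size.

**Lemma 3.5.** *Let $\phi$ be admissible. For bounded $|w-w'|$,*
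$$|\phi^{s,\pm}(w)-\phi^{s,\pm}(w')|\le C\big(e^{-s}|y_\pm(w-w')|\big)^\alpha+o(1),\tag{3.8}$$
*with $C$ independent of $s$. In particular $\phi^{s,\pm}\in\mathcal L_\pm$. Moreover,*
$$\bar\mu(\phi^{s,\pm})=\bar\mu(\phi\,\Lambda_\pm/\Lambda).\tag{3.9}$$

*Proof.* Apply Lemma 2.4 to the segment from $w$ to $w'$, with $r=L-s$. Then $D\le Ce^{-s}|y_\pm(w-w')|+o(1)$. We may assume $D\le\epsilon_0$, since otherwise (3.8) is trivial. At equal times the two orbits end within distance $CD$, and their integrals of $\Lambda_\pm$ differ by $O(D^\alpha)$. Also $L(w)-L(w')=o(1)$ and $|\partial_r(\phi\circ\Phi_r^\pm)|\le C$. This proves (3.8).

The same argument, with $f=\Lambda_\pm\phi$ in Lemma 2.4, shows that
$$b_\pm=\int_0^{L-s}\phi\circ\Phi^\pm_r\,dr$$
is $\pm$-regular. Since $\mathsf HL=(\Lambda_--\Lambda_+)/2$, we have
$$\pm\mathsf Hb_\pm=\Lambda\,\phi^{s,\pm}-\Lambda_\pm\phi .$$
Now Lemma 3.4 gives (3.9). ∎

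### 3.5. Proof of Proposition 3.2

We first find a set which carries no mass. We then count the scales at which this set leaves gaps, and finally magnify $u$ at a point with gaps in both directions.

Choose $N=N_h\to\infty$ so slowly that the sum of $v_c\|u_c\|^2$ over the cells of depth at most $2N$ converges to the sum of the individual limits. Then
$$\lim_{n_0\to\infty}\ \limsup_{h\to0}\sum_{n_0\le\operatorname{depth}(c)\le2N}v_c\|u_c\|^2=0.\tag{3.10}$$

**Step 1: A set without mass.** Let $F\ge0$ be a fixed smooth function of $n/N$, equal to $0$ for $n\le N/2$ and to $1$ for $n\ge N$. Put $b=(Fx\xi\,\ell^{-m-1})^\sharp$ near each flat orbit. By (2.1) with $d=0$ and (2.2),
$$v^{-1}\mathsf Hb=mFZ^2+O(1/N).$$
Lemma 3.4 gives $\mu(FZ^2)=0$. In other words, the deep mass lies along the separatrices.

Choose a disc $\omega_0\Subset\omega$ whose closure misses the flat geodesics. Let $\phi=\phi_1+\phi_2$ be admissible, where:

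- $\phi_1$ is supported over $\omega_0$ and equals $1$ over its center;
- $\phi_2$ is supported in $\{n\ge N,\ |Z|\ge\delta/2\}$ and equals $1$ on $\{n\ge N+1,\ |Z|\ge\delta\}$.

We have $\mu(\phi_1)=0$ because $\|\tilde u\|_\omega\to0$, and $\mu(\phi_2)=0$ by positivity. By (3.9),
$$\bar\mu(\phi^{s,\pm})=0\qquad\text{for every }s.\tag{3.11}$$

**Step 2: Counting scales.** Choose functions $g_\pm$, admissible uniformly in $n_0$, such that
$$g_\pm=1\ \text{ on }\ \{n\le n_0\}\cup\{n\ge N+3,\ |Z|\le\delta,\ \mp x\xi>0\},$$
$$\operatorname{supp}g_\pm\subset\{n\le n_0+1\}\cup\{n\ge N+2,\ |Z|\le2\delta,\ \mp x\xi>0\}.$$
Write $g_\pm^s$ for $(g_\pm)^{s,\pm}$.

On $\{n\le n_0\}$ we have $\Lambda_+g_++\Lambda_-g_-=2\Lambda$. On $\{n\ge N+3,\ |Z|\le\delta\}$ this function equals the larger of $\Lambda_+$ and $\Lambda_-$. By Lemma 2.3(3), it is at least $(1+3c_1)\Lambda$ on both sets, with $c_1>0$ independent of $n_0$.

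The rest of $M_0$ is covered by $\{\phi_2=1\}$ and $\{n_0\le n\le N+3\}$. The first set has no mass, and the second has small mass by (3.10). Fixing $n_0$ large and using (3.9), we obtain
$$\bar\mu(g_+^s)+\bar\mu(g_-^{s'})\ge1+2c_1\qquad\text{for all }s,s'.\tag{3.12}$$

We now pass to a positive measure. Let $e_w$ be the standard Gaussian wave packet centered at $w$. Let $\mathbb P_h$ be the probability measure on pairs $(c,w)$ with density proportional to $\Lambda(w)|\langle u_c,e_w\rangle|^2$. Here $w$ ranges over the points within distance $h_c^{-1/4}$ of $\operatorname{supp}\psi_c$; the omitted mass is negligible.

The integral of $a$ against $|\langle u_c,e_w\rangle|^2dw$ is a constant times the Weyl pairing of $a$ convolved with a fixed Gaussian. By (3.8), this convolution changes $g^s_\pm$ by $O(e^{-\alpha s})$ in the seminorm of $\mathcal L_\pm$. Fix $s_0$ large. Then (3.12) and inclusion–exclusion give
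$$\lim\mathbb P_h\big(g_+^{s_0}>0\text{ and }g_-^s>0\big)\ge c_1\qquad\text{for all }s\ge s_0 .$$

Let $s_j=s_0+jS$, with $S$ to be chosen in Step 3. Given $k\in\mathbb N$, let $\bar k=\lceil2k/c_1\rceil$. Call $(c,w)$ *$k$-good* if $g_+^{s_0}(w)>0$, and $g_-^{s_j}(w)>0$ for at least $k$ of the indices $1\le j\le\bar k$. Summing the last inequality over these indices gives
$$\lim\mathbb P_h(k\text{-good})\ge c_1/2.\tag{3.13}$$
This bound does not depend on $k$.

**Step 3: Gaps.** Suppose $g^s_\pm(w)>0$. Take the curve in (E) from this point, with $r=L-s$. Its image starts in $\operatorname{supp}g_\pm$, so by Lemma 2.5 some orbit from the image meets $\{\phi=1\}$ within bounded time. Hence there are $w'$ and $s'$ with
$$|w'-w|\le Ce^s,\qquad|s'-s|\le C,\qquad\phi^{s',\pm}(w')=1 .$$
Here and below the constants do not depend on $s$ or $k$. Set
$$a_\pm=\int_{s_0-C-1}^{s_{\bar k}+C+1}\phi^{t,\pm}\,dt\in\mathcal L_\pm .$$
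Then $\mu(a_\pm)=0$ by (3.11). By (3.8) and the bound $|\partial_t\phi^{t,\pm}|\le C$, there are $c_2,\nu>0$ such that $a_\pm\ge c_2$ on each bounded part of the slab
$$|y_\pm(\cdot-w')|\le\nu e^s$$
when $h$ is small.

Mollify $a_\pm$ with error at most $c_2/8$, and compose with a smooth function equal to $0$ below $c_2/4$ and to $1$ above $c_2/2$. This gives smooth $\tilde a_\pm\in\mathcal L_\pm$, equal to $1$ on these slabs, with $\tilde a_\pm^2\le Ca_\pm$. By Lemma 3.3,
$$\lim\sum_cv_c\|\operatorname{Op}(\tilde a_\pm)u_c\|^2=0.\tag{3.14}$$

In the variable $y=y_\pm(\cdot-w)$, the slab contains an interval $I$ with
$$|I|=\nu e^s/2,\qquad I\subset\{\nu e^s/2\le|y|\le Ce^s\}.\tag{3.15}$$
Choose $S$ so large that intervals belonging to different $s_j$ are disjoint.

**Step 4: Magnification.** For a function $f$ in the cell $c$, put
$$W_f(w)=\int_{\mathbb R^4}\langle w'\rangle^{-5}|\langle f,e_{w+w'}\rangle|^2\,dw' ,$$
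so that $\int W_f\,dw=C\|f\|^2$. Fix $k$. By (3.7), (3.13), (3.14) and Chebyshev's inequality, along a subsequence there are $k$-good points $(c,w_h)$ at which
$$0<W_{u_c}\le C_0|\langle u_c,e_{w_h}\rangle|^2,\qquad W_{\operatorname{Op}(\tilde a_\pm)u_c}=o(1)\,|\langle u_c,e_{w_h}\rangle|^2 .$$
The constant $C_0$ does not depend on $k$.

Translate $u_c$ in phase space so that $w_h$ becomes the origin, and divide by $|\langle u_c,e_{w_h}\rangle|$. The resulting sequence is bounded in $\mathcal S'(\mathbb R^2)$. Pass to a subsequence on which it converges, together with the forms $y_\pm$ and the translated symbols $\tilde a_\pm$. The limit $f_k$ satisfies
$$|\langle f_k,e_0\rangle|=1,\qquad W_{f_k}(0)\le C_0,\qquad\operatorname{Op}\big(\Theta_\pm(y_\pm)\big)f_k=0 .$$
Here $\Theta_+=1$ on an interval (3.15) with $s=s_0$, and $\Theta_-=1$ on $k$ disjoint intervals of the form (3.15).

The forms $y_\pm$ are bounded and their bracket is bounded away from zero. So a metaplectic transformation from a compact family takes $y_+$ to the first coordinate $y_1$, and $y_-$ to a multiple, of size $\asymp1$, of the dual variable $\eta_1$. After this transformation, $f_k$ vanishes for $y_1$ in one interval, and $\hat f_k$ vanishes for $\eta_1$ in $k$ disjoint intervals. The length of each of the latter is comparable to its distance from the origin, which is bounded below.

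Now let $k\to\infty$. Along a subsequence, $f_k\to f$ in $\mathcal S'$, and the $y_1$-intervals contain a fixed open interval. The normalization gives $f\ne0$. On the other hand, pairing with an arbitrary Schwartz function of $y_2$ and applying Lemma A.1 gives $f=0$. This contradiction proves Proposition 3.2. ∎

## 4. Quasimodes

We show that the exponents in Theorems 1 and 2 are optimal. The scale of the construction is that of [CW].

Take a primitive flat geodesic of order $m$ and length $l$. For large $\lambda\in(2\pi/l)\mathbb N$, put $d=\lambda^{-1/(m+1)}$. On the Fermi annulus consider $e^{i\lambda\theta}\psi(x/d)$, where $0\ne\psi\in C_c^\infty(\mathbb R)$. Since $A=1+O(x^{2m})$, applying $\Delta+\lambda^2$ gives a function of size
$$O(d^{-2}+\lambda^2d^{2m})=O(\lambda^{2/(m+1)}).$$
Push this function down to $X$. Self-intersections of the geodesic are transversal, so the sheets overlap in area $O(d^2)=o(d)$. After normalization we obtain $u_\lambda$, supported in a fixed compact set, with
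$$\|u_\lambda\|=1,\qquad\|(\Delta+\lambda^2)u_\lambda\|\le C\lambda^{2/(m+1)} .$$
This gives the lower bound in Theorem 2. It also shows that the power $h^{-2m/(m+1)}$ in Theorem 3 is optimal when $\overline\omega$ misses the geodesic.

By Duhamel's formula, $|\langle e^{it\Delta}u_\lambda,u_\lambda\rangle|\ge1/2$ for $0\le t\le c\lambda^{-2/(m+1)}$. Integration by parts in $\theta$ and interpolation give $\|\langle r\rangle^su_\lambda\|_{H^{-\beta}}\le C\lambda^{-\beta}$ for $0\le\beta\le1$. Hence
$$\int_0^T\|\langle r\rangle^{-s}e^{it\Delta}u_\lambda\|_{H^\beta}^2\,dt\ge c\,\lambda^{2\beta-2/(m+1)},$$
which is unbounded if $\beta>1/(m+1)$.

## 5. Resolvent estimates and local smoothing

It remains to prove the upper bounds in Theorems 1 and 2. Now $X$ is asymptotically conic.

**Step 1: Closing the ends.** We embed $\{r\le R\}$, for large $R$, in a closed surface with no new flat geodesics. For $r\ge R$, replace $A$ by $\chi_1(r)A+F(r)$, where $\chi_1$ falls from $1$ to $0$ on $[R+1,R+2]$. Choose $F$ to vanish for $r\le R$, to have $F''>0$ for $r>R$ with $F''$ large on $[R+1,R+2]$, and to equal a multiple of $e^r$ for large $r$.

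The curvature is now negative for $r>R$. Far out, each end is a neighborhood of $y=0$ in the hyperbolic half-plane $y^{-2}(dy^2+d\theta^2)$, modulo a translation. From each end remove an even number of small, equally spaced half-discs centered on $y=0$, with neighbors meeting at right angles. What remains is compact, with right-angled geodesic boundary. Color the sides alternately, double along the sides of one color, and then double along the remaining boundary.

The result is a smooth closed surface with $K\le0$. Its flat geodesics are copies of those of $X$. Thus (3.3) applies to functions supported in $\{r<R\}$.

**Step 2: Proof of Theorem 2.** Let $R_h=(P\pm i0)^{-1}$. We use the theorem of Cardoso and Vodev [CV, (1.5)]; see [Da, §4] for its application to these metrics. It states that, whatever the trapping, for large $r_0$ and small $h$,
$$\|\mathbf 1_{r\ge r_0}r^{-s}R_h\,r^{-s}\mathbf 1_{r\ge r_0}\|\le Ch^{-1}.\tag{5.1}$$
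Let $\chi_{\rm out}=r^{-s}\mathbf 1_{r>r_0+1}$, and let $\chi_{\rm in}$ be the indicator function of the complementary compact set. Let $\chi_2$ fall from $1$ to $0$ on $[r_0+2,r_0+3]$, and take $R=r_0+5$ in Step 1. By elliptic regularity, $\|[P,\chi_2]u\|$ is at most $Ch$ times the norms of $u$ and $Pu$ near $\operatorname{supp}d\chi_2$.

First let $u=R_h\chi_{\rm out}f$ and $\omega=\{r_0<r<r_0+4\}$. Apply (3.3) to $\chi_2u$ with $f_1=0$. By (5.1), $\|u\|_\omega\le Ch^{-1}\|f\|$ and $\|f_2\|\le C\|f\|$. Taking adjoints as well, we get
$$\|\chi_{\rm in}R_h\chi_{\rm out}\|+\|\chi_{\rm out}R_h\chi_{\rm in}\|\le Cv_h^{-1/2}h^{-1}.\tag{5.2}$$
Such square-root bounds also appear in [DV2].

Next let $u=R_h\chi_{\rm in}f$ and $\omega=\{r_0+1<r<r_0+4\}$. Apply (3.3) to $\chi_2u$ with $f_1=\chi_{\rm in}f$ and $f_2=[P,\chi_2]u$. Using (5.2) for $\|u\|_\omega$, we find
$$\|\chi_{\rm in}R_h\chi_{\rm in}\|\le Cv_h^{-1}h^{-1}=Ch^{-2m/(m+1)} .$$
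Together with (5.1) and (5.2), and after multiplication by $h^2=\lambda^{-2}$, this is Theorem 2. ∎

**Step 3: Proof of Theorem 1.** Bounded frequencies are harmless on a finite time interval, so let $u_0$ have spectrum above a large constant. Theorem 2 and Kato's smoothing theorem [RS, §XIII.7] give
$$\int_{\mathbb R}\|\langle r\rangle^{-s}e^{it\Delta}u_0\|^2_{H^\beta}\,dt\le C\|u_0\|^2_{H^{\beta-1/(m+1)}}$$
for $\beta=0$. Applying this to $(1-\Delta)u_0$ and using elliptic regularity gives it for $\beta=2$. Interpolate to $\beta=1/(m+1)$. ∎

## Appendix A. A gap theorem

The following is a sequential form of Beurling's gap theorem; see [Ko, Chapter VII]. The proof is the classical one.

**Lemma A.1.** *Let $\nu>0$ and let $f_k\to f$ in $\mathcal S'(\mathbb R)$. Suppose that all $f_k$ vanish on a fixed open interval, and that $\hat f_k$ vanishes on $k$ disjoint open intervals $I$, each satisfying $|I|\ge\nu(1+\sup_I|\eta|)$. Then $f=0$.*

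*Proof.* Replace $f_k$ by $\chi\cdot(\psi*f_k)$, where $\psi$ and $\hat\chi$ are smooth with small compact supports. The hypotheses persist with smaller intervals, and the convergence now holds in $L^1$. It suffices to treat this case for all such $\chi$ and $\psi$. After a translation, $f_k=0$ on $[-a,a]$ for some $a>0$. Put
$$F_k^\pm(\eta)=\int_{\pm y>0}e^{-iy\eta}f_k(y)\,dy .$$
These functions are holomorphic in the lower and upper half-planes respectively, are continuous up to the real axis, and are bounded by $Ce^{-a|\operatorname{Im}\eta|}$.

On each $I$ we have $F_k^+=-F_k^-$. So these two functions join to a holomorphic function on the disc with diameter $I$. The mean value inequality on circles of radius $|I|/4$ gives
$$\log|F_k^+|\le\log C-\frac{a|I|}{2\pi}$$
on the middle half of $I$. At a fixed point $\eta_0$ of the lower half-plane, the Poisson inequality now yields
$$\log|F_k^+(\eta_0)|\le\log C-c\sum_I\frac{|I|^2}{(1+\sup_I|\eta|)^2}\le\log C-c'k .$$
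Hence $F_k^+\to0$ pointwise, and so $f=0$ on $y>0$. The same argument applies on $y<0$. ∎
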